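\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,titlesec,hyperref}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\titleformat{\section}{\normalfont\large\sc\centering}{\thesection.}{0.5em}{}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\bm}{\bar{\mu}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{\textbf{\large THE ATTENUATED RAY TRANSFORM FOR MAGNETIC AND THERMOSTAT FLOWS ON SURFACES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} On a simple magnetic surface the ray transform attenuated by a connection and Higgs field is known to be injective up to gauge. We prove this with conjugate points allowed, on every nontrapping surface with strictly convex boundary whose magnetic field does not change sign. The connection and Higgs field are arbitrary. The result also holds for all nontrapping Gaussian thermostats, for all simple flows of vertical degree at most two, and locally at a strictly convex boundary point. Without a restriction on the degree it is false, even for curves arbitrarily close to straight lines. This disproves conjectures of Jathar, Kar and Railo.

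\section{Introduction}
\subsection{\normalsize Magnetic and Thermostat Flows}
Let $(M,g)$ be a compact, connected, oriented Riemannian surface with boundary, and let $\pi:SM\to M$ be its unit circle bundle. Write $X$ for the geodesic vector field and $V$ for the generator of rotations in the fibres. A real function $\lambda\in C^\infty(SM)$ determines the vector field
\[F:=X+\lambda V,\]
whose flow $\varphi_t$ traces out the unit speed curves of geodesic curvature $\lambda(\gamma,\dot\gamma)$. A function on $SM$ has \emph{degree at most $m$} if its Fourier modes in the fibre vanish for $|k|>m$. The flow is \emph{magnetic} if $\lambda$ has degree $0$, and it is a \emph{Gaussian thermostat} if $\lambda$ is a $1$-form.

Let $r$ be a boundary defining function, positive inside $M$. The boundary is \emph{strictly convex} at $x$ if $F^2r(x,v)<0$ for both unit vectors $v$ tangent to $\partial M$. The flow is \emph{nontrapping} if every orbit leaves $M$ in finite time. It has \emph{no conjugate points} if $d\varphi_t(V)\notin\operatorname{span}(F,V)$ for $t\ne0$. We call $(M,g,\lambda)$ \emph{simple} if it has all three properties. We shall also use the Lipschitz function
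\[\lambda^\sharp(x,v):=\max\{\lambda(x,v),-\lambda(x,-v)\}=\lambda_{\rm odd}+|\lambda_{\rm even}|,\]
where parity refers to $v\mapsto-v$. If $\lambda_{\rm even}$ does not change sign, then $\lambda^\sharp$ and $\lambda$ define the same curves up to reversal of time.

\subsection{\normalsize Connections and Higgs Fields}
A connection is a smooth $\C^{n\times n}$-valued $1$-form $A$, and a Higgs field is a smooth map $\Phi:M\to\C^{n\times n}$. Neither is assumed skew-Hermitian. Put $d_A=d+A$ and $\A=A+\Phi$, so that $\A$ is a general matrix function of degree at most $1$. Let $\partial_+(SM)$ and $\partial_-(SM)$ be the incoming and outgoing boundaries. For $f\in C^\infty(SM,\C^n)$ let $u^f$ solve
\[(F+\A)u^f=-f,\qquad u^f|_{\partial_-(SM)}=0.\]
The \emph{attenuated ray transform} is $I_\A f:=u^f|_{\partial_+(SM)}$. The \emph{scattering data} are $C^{A,\Phi}_+:=U|_{\partial_+(SM)}$, where $(F+\A)U=0$ and $U|_{\partial_-(SM)}=\Id$.

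\subsection{\normalsize Summary of the Results}
Ainsworth \cite{Ain} proved injectivity of $I_\A$ up to gauge on simple magnetic surfaces for skew-Hermitian $\A$, extending the geodesic results of \cite{SU,PSU1}. Paternain and Salo \cite{PS} removed the skew-Hermitian hypothesis for simple metrics, and Jathar, Kar and Railo \cite{JKR} did so for simple magnetic systems. The paper \cite{JKR} leaves open the case of simple Gaussian thermostats, which was known under negative curvature \cite{AR}. It also conjectures injectivity for every nontrapping $\lambda$ with strictly convex boundary. Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g,\lambda)$ be nontrapping with strictly convex boundary, and let $\deg\lambda\le2$. Assume that at least one of the following holds:
\begin{enumerate}
\item[(a)] there are no conjugate points;
\item[(b)] the flow of $\lambda^\sharp$ is nontrapping.
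\end{enumerate}
Let $A,\Phi$ be arbitrary, and let $f$ be the sum of a smooth function $f'$ and a smooth $1$-form $f''$ on $M$, both $\C^n$-valued. If $I_\A f=0$, then $f'=\Phi p$ and $f''=d_Ap$ for some $p\in C^\infty(M,\C^n)$ with $p|_{\partial M}=0$.
\end{theorem}

Condition (b) is automatic for geodesic flows, for Gaussian thermostats, and for magnetic fields with $\lambda\ge0$ or $\lambda\le0$. In these cases nontrapping and strict convexity are the only hypotheses. There is also a local statement.

\begin{theorem}\label{local}
Let $\deg\lambda\le2$, let $\partial M$ be strictly convex at $x_0$, and let $O$ be a neighbourhood of $x_0$ in $M$. Let $\A$ and $f$ be as above. Suppose that $I_\A f$ vanishes on every orbit in $O$ with both endpoints on $\partial M$. Then near $x_0$ we have $f'=\Phi p$ and $f''=d_Ap$, with $p$ smooth and zero on $\partial M$.
\end{theorem}

If $f''=0$, then $p$ is parallel, so $f'=0$ near $x_0$. In particular the Euclidean attenuated Radon transform with smooth attenuation is locally injective, when both orientations of each line are used. For general smooth weights local injectivity fails \cite{Bo2}.

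\begin{theorem}\label{gauge}
Under the hypotheses of Theorem~\ref{main}, $C_+^{A,\Phi}=C_+^{B,\Psi}$ implies that $B=U^{-1}dU+U^{-1}AU$ and $\Psi=U^{-1}\Phi U$ for a smooth $U:M\to GL(n,\C)$ with $U|_{\partial M}=\Id$.
\end{theorem}

\begin{theorem}\label{tensor}
Assume the hypotheses of Theorem~\ref{main}, with $\deg\lambda\le1$. If $f$ has degree at most $m\geq1$ and $I_\A f=0$, then $f=(F+\A)p$ for a smooth $p$ of degree at most $m-1$ which vanishes on $\partial(SM)$. The same holds near $x_0$ under the hypotheses of Theorem~\ref{local}, with $\deg\lambda\le1$.
\end{theorem}

Without attenuation, injectivity on functions and $1$-forms holds for every simple $\lambda$ \cite{AD}. With attenuation it does not.

\begin{theorem}\label{counter}
Let $M$ be the Euclidean disc of radius $2$. For every $l\ge2$ and $\delta>0$ there are a simple $\lambda\in C^\infty(SM)$ with $\|\lambda\|_{C^l}<\delta$, an integer $N$, and a nonzero $f\in C_c^\infty(M^\circ,\C)$ such that $I_\A f=0$ for $A=0$, $\Phi=iN$. For this $\lambda$ the conclusion of Theorem~\ref{gauge} also fails, with $n=2$.
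\end{theorem}

Thus Conjectures 1.1--1.3 of \cite{JKR} are false as stated. We do not settle the case in which $\deg\lambda\le2$ but both (a) and (b) fail; for a magnetic flow this requires conjugate points and a field which changes sign. Nor do we treat finite degrees above $2$, or higher dimensions.

For the geodesic transform without attenuation, local injectivity and injectivity on nontrapping surfaces were recently obtained in \cite{TT}; see also \cite{LR}. The suggestion that an orbit meeting the support at a single point should suffice comes from \cite{TT}. We have seen only excerpts of these two preprints and cannot compare proofs. No result of theirs is used here.

We work on the transport twistor space of Bohr and Paternain \cite{BP1,BP2}, whose Stein-like behaviour for simple metrics is studied in \cite{BP1,BMP}. We construct plurisubharmonic functions on it explicitly. H\"ormander's $L^2$ estimate then takes the place of both the energy identity and the integrating factors in \cite{Ain}. The weight in Lemma~\ref{barrier} is modelled on the Hartogs phenomenon and on Kashiwara's lemma \cite[\S9.6]{Ho}. The counterexample adapts Boman's layered construction \cite{Bo1}, with the curves perturbed instead of the weight.

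\section{Preliminaries}
Suppose $M$ is nontrapping with strictly convex boundary. The flow retracts $SM\cong M\times S^1$ onto $\partial_+(SM)\cong\partial M\times[0,1]$, so $M$ is a disc. Hence we may take $M\subset\C$ and $g=e^{2\ell}|dz|^2$, with $z=x+iy$. For the local theorem we use local isothermal coordinates instead. Directions are written $\mu=e^{i\theta}$. Then
\[e^{\ell}F=\mu\partial_z+\bm\partial_{\bar z}+(e^\ell\lambda-\ell_x\sin\theta+\ell_y\cos\theta)\partial_\theta .\]
Multiplying the transport equation by $e^\ell$ preserves all our hypotheses and conclusions. So from now on \emph{the metric is Euclidean}, and
\[F=\mu\partial_z+\bm\partial_{\bar z}+\lambda V,\qquad V=\partial_\theta.\]
We expand $u=\sum u_k(z)\mu^k$ and call $u$ \emph{holomorphic} if $u_k=0$ for $k<0$. Except in Section~\ref{seccounter}, $\deg\lambda\le2$.

We extend $\lambda$ and $\A$ beyond $M$ by extending their coefficients. Simplicity is an open condition, so a slight enlargement of a simple surface is simple. By dilation, so is every sufficiently small disc.

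Let $\D$ be the open unit disc, $\bar Z=M\times\bar\D$, $Z=M^\circ\times\D$ and $q=1-|\mu|^2$, so that $SM=\{q=0\}$. Since $\deg\lambda\le2$, the function $P=i\mu^2\sum\lambda_k\mu^k$ is a polynomial in $\mu$. Put
\[\Xi=\mu^2\partial_z+\partial_{\bar z}+P\partial_\mu,\qquad E=\Xi-\bm^2P\partial_{\bm}.\]
Then $E=\mu F$ on $SM$ and $Eq=-\bm Pq$. On holomorphic functions $\mu F=\Xi$, so $\mu(F+\A)$ preserves them.

The fields $\Xi$ and $\partial_{\bm}$ commute, and for $q>0$ they are independent of their conjugates. They therefore span $T^{0,1}Z$ for a complex structure on $Z$. This is the twistor space of \cite{BP1,BP2}. We write $(0,1)$-vectors as
\[W=\alpha E+b\,\partial_{\bm},\qquad |W|^2:=|\alpha|^2+q^{-2}|b|^2 .\]
The Levi form of a real function $s$ is
\[\Le s(W)=\partial\bar\partial s(\bar W,W)=\bar WWs-[\bar W,W]^{0,1}s,\]
and $s$ is plurisubharmonic (psh) if $\Le s\ge0$.

\begin{lemma}\label{frame}
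The brackets of the frame $E,\bar E,q\partial_\mu,q\partial_{\bm}$ have coefficients in $C^\infty(\bar Z)$ with respect to this frame. For real $s\in C^\infty(\bar Z)$,
\begin{equation}\label{levi}
\Le s(W)=s_{\mu\bm}|b|^2+\frac2q\re(\bm\,\bar b\,\alpha Es)+O(\|s\|_{C^2})(|\alpha|^2+|\alpha||b|).
\end{equation}
\end{lemma}
\begin{proof}
The field $\bar E-\bm^2E$ vanishes on $SM$, so it is divisible by $q$. Comparing horizontal parts gives, modulo smooth vertical fields,
\begin{equation}\label{dz}
\partial_z\equiv\frac{\bar E-\bm^2E}{1-|\mu|^4},\qquad\partial_{\bar z}\equiv\frac{E-\mu^2\bar E}{1-|\mu|^4}.
\end{equation}
Thus the frame generates the same $C^\infty(\bar Z)$-module as $E$ together with all fields $qY$, $Y$ smooth. This module is closed under brackets because $q$ divides $Eq$.

Take $\alpha,b$ constant. Modulo smooth vertical fields, $[\partial_\mu,E]\equiv2\mu\partial_z$ and $[\bar E,\partial_{\bm}]\equiv-2\bm\partial_{\bar z}$. By \eqref{dz}, the $(0,1)$-part of each is $-q^{-1}\bm E$ plus a smooth field. The $(0,1)$-part of $[\bar E,E]$ is smooth. Hence the only unbounded term in $\Le s$ is $q^{-1}(\alpha\bar b+\bar\alpha b)\bm Es$. Since $\bm E$ is real on $SM$, this gives \eqref{levi}.
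\end{proof}

We call $z_0$ a \emph{convex point} of a compact set $K\ni z_0$ if there is a smooth $r$ near $z_0$ such that $r(z_0)=0$, $dr(z_0)\neq0$, $r\ge0$ on $K$, and $F^2r(z_0,v)<0$ for both $v$ with $dr(v)=0$. Equivalently, $K$ lies locally on the left of an oriented $C^2$ curve through $z_0$ whose curvature there exceeds $\lambda^\sharp$. Adding a small multiple of $|z-z_0|^2$, we may assume that $r>0$ on $K\setminus\{z_0\}$ near $z_0$. For geodesics the next lemma also follows from the convex foliation given by curve shortening \cite{BGL}.

\begin{lemma}\label{convex}
If $\partial M$ is strictly convex and $\lambda^\sharp$ is nontrapping, then every nonempty compact $K\subset M$ has a convex point.
\end{lemma}
\begin{proof}
In this proof, orbits are those of $\lambda^\sharp$. Suppose the lemma fails, and let $K^*$ be the closure of the union of all compact subsets of $M$ without convex points.

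Then $K^*$ has no convex point either. Indeed, if $r$ exhibited one, then minimising $r$ near it over one of those subsets would give a convex point of that subset. In particular $K^*\subset M^\circ$. Since $\lambda^\sharp(z,v)+\lambda^\sharp(z,-v)\ge0$, an interior point of an orbit segment is not a convex point of any set containing the segment. By maximality, $K^*$ contains every orbit segment in $M$ with endpoints in $K^*$. Note that any two nearby points are joined by a short orbit, by shooting.

Call $(z_0,v)$ a \emph{support pair} if $z_0\in K^*$ and $K^*$ lies locally on the left of a $C^1$ curve through $z_0$ with direction $v$. A point of $K^*$ nearest to $\partial M$ gives one. Choose coordinates with $z_0=0$ and $v=1$. The short orbit from $0$ to a nearby point of $K^*$ lies in $K^*$, so it starts into the closed upper half plane. Hence
\[K^*\cap Q\subset\{y\ge-C_1x^2\},\qquad Q=\{|x|,|y|\le\eps\},\]
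with $C_1$ and the small number $\eps$ independent of the support pair. Orbits of slope at most $1$ are graphs solving $y''=a(x,y,y')$ with $a$ Lipschitz. No graph with $y''>a(x,y,y')$ can touch $K^*$ from below.

Fix $C_0$ with $2C_0>\sup|a|$, and put $h_\pm=C_0x^2\pm(C_0+C_1+1)\eps x$. The minimum of $y-h_\pm$ over $K^*\cap Q$ is at most $0$. It cannot be attained inside $Q$, on the top or bottom, or on the side $x=\mp\eps$. So it is attained on $x=\pm\eps$, and the lowest point of $K^*$ on each side of $Q$ has height $O(\eps^2)$. Let $y=h(x)$ be the short orbit joining these two points from left to right. It lies in $K^*$.

Suppose $K^*\cap Q$ has a point below this orbit. Then for some $c>0$, with $c=O(1)$, the graph of $\tilde h=h-c(2\eps^2-x^2)$ touches $K^*$ from below inside $Q$. But
\[\tilde h''-a(x,\tilde h,\tilde h')\geq 2c-Cc\eps>0,\]
which is impossible. Hence $h(0)\le0$. As $h\ge-C_1x^2$, we get $h(0)=h'(0)=0$. So this is the orbit of $(z_0,v)$, and it consists of support pairs for $|x|<\eps$. Iterating, the orbit never leaves $K^*$, a contradiction.
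\end{proof}

\section{Holomorphic Solutions with Weights}
In this section $(M,\lambda)$ is simple. Enlarge $M$ to a simple surface $M_1$. Let $a_1,a_2:SM\to\R/2\pi\mathbb{Z}$ be the positions on $\partial M_1$ at which an orbit leaves and enters. These functions are smooth and $Fa_j=0$. A vector lies in $\ker da_j$ exactly when the flow carries it into $\operatorname{span}(F,V)$ at the corresponding endpoint. As there are no conjugate points,
\[Va_j\ne0,\qquad da_1\wedge da_2\ne0 .\]
We choose signs so that $Va_j>0$. By Borel's lemma, $a_j$ extends to a smooth function $\zeta_j=\xi_j+i\eta_j$ near $SM$ in $\bar Z$ such that $\partial_{\bm}\zeta_j$ is flat, that is, vanishes to infinite order at $q=0$.

\begin{lemma}\label{coord}
Near $SM$ we have $\eta_j=qe^{\kappa_j}$ with $\kappa_j$ smooth, and
\begin{gather*}
W\zeta_j=O(q^\infty)|W|,\qquad \Le\xi_j,\ \Le\eta_j=O(q^\infty)|W|^2,\\
|W\eta_1|^2+|W\eta_2|^2\asymp q^2|W|^2 .
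\end{gather*}
\end{lemma}
\begin{proof}
The function $\Xi\zeta_j$ vanishes on $SM$, and $\partial_{\bm}\Xi\zeta_j=\Xi\partial_{\bm}\zeta_j$ is flat. Hence $\Xi\zeta_j$ is flat. So $\bar\partial\zeta_j$ is flat, and so is $\partial\bar\partial\zeta_j$ by Lemma~\ref{frame}.

The Cauchy--Riemann equation gives $\eta_j=\frac12qVa_j+O(q^2)$. With $\beta=b/q$,
\[W\eta_j/\eta_j=-\mu\beta+(E\kappa_j-\bm P)\alpha+O(q)\beta .\]
At $q=0$ the determinant of these two linear forms in $(\alpha,\beta)$ is a nonzero multiple of
\[F(\kappa_1-\kappa_2)=\frac{da_1\wedge da_2\,([F,V],V)}{Va_1\,Va_2}.\]
This is nonzero because $F,V,[F,V]$ is a frame on $SM$.
\end{proof}

\begin{lemma}\label{peak}
Let $\gamma\subset SM$ be a maximal orbit and $\mathcal N$ a neighbourhood of $\gamma$ in $\bar Z$. There is a continuous $\phi_\gamma\ge0$ on $\bar Z$ which is psh in $Z$, positive on $\gamma$, and zero outside $\mathcal N$.
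\end{lemma}
\begin{proof}
Near $\gamma$ put $s=\sum_j\big(2\eta_j^2-\eta_j-(\xi_j-a_j(\gamma))^2\big)$. By Lemma~\ref{coord},
\[\Le s=2\sum_j|W\eta_j|^2+O(q^\infty)|W|^2\ge0\]
for small $q$. On a small compact neighbourhood of $\gamma$ we have $s\le0$, with equality only on $\gamma$. For small $\delta>0$, extend $\max(s+\delta,0)$ by zero.
\end{proof}

Fix a function $\varrho=qe^\kappa$, with $\kappa\in C^\infty(\bar Z)$ real, which equals $\eta_1$ near $SM$. Then
\begin{equation}\label{rho}
e^{-\kappa}W\varrho=-\mu b+O(q)(|\alpha|+|b|),\qquad\Le\varrho=O(q)(|\alpha|^2+|b|^2).
\end{equation}
The next lemma is the central computation.

\begin{lemma}\label{barrier}
Let $r\in C^\infty(M)$ be real, let $|v_0|=1$, and let $Q\subset\bar Z$ be a compact set on which $Er\ne0$ and $\mu\ne v_0$. There are a smooth function $\sigma(\mu)\ge1$ and a constant $L'\ge1$ with the following property. Let $\eps>0$ be sufficiently small, put $s=\sigma-r/\eps$, and let $\chi\in C^\infty(\R)$ satisfy $0\le\chi\le\chi'$ and $\chi''\ge L'\chi'$. Then for some $c>0$,
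\[\Le\big(\varrho\,\chi(s)\big)\ge c\,q\,\chi'(s)(|\alpha|^2+|b|^2)\qquad\text{on }Q\cap\{q>0\}.\]
\end{lemma}
\begin{proof}
Take $\sigma=\exp\big(L(4-|\mu-v_0|^2)\big)$ with $L\ge1$. Then $\sigma_{\bm}=-L(\mu-v_0)\sigma$, and so
\begin{gather*}
\sigma_{\mu\bm}=(L^2|\mu-v_0|^2-L)\sigma,\\
-2\re(\bm\sigma_{\bm})=L\sigma(|\mu-v_0|^2-q)\ge-L\sigma q .
\end{gather*}
Below, $C$ is independent of $L$ and $\eps$, and $\eps$ is small depending on $L$. Thus $\|s\|_{C^2}\le C/\eps$, and $|Es|\ge1/(C\eps)$ on $Q$. Put $D=Ws=\alpha Es+b\sigma_{\bm}$. Then
\begin{equation}\label{alpha}
|\alpha|\le C\eps(|D|+L\sigma|b|)\le C(|D|+|b|).
\end{equation}
By the product and chain rules,
\[\Le(\varrho\chi(s))=\varrho\chi''|D|^2+\varrho\chi'\Le s+2\chi'\re(W\varrho\cdot\bar D)+\chi\Le\varrho .\]
Insert \eqref{levi} and \eqref{rho}, and substitute $\alpha Es=D-b\sigma_{\bm}$. The term $2e^\kappa\chi'\re(\bm\bar bD)$ coming from $\Le s$ cancels the term $-2e^\kappa\chi'\re(\mu b\bar D)$ coming from $W\varrho$. Every error term carries a factor $q$, and we obtain
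\begin{align*}
\varrho^{-1}\Le(\varrho\chi(s))\ge{}&\chi''|D|^2+\chi'|b|^2\Big(\sigma_{\mu\bm}-\frac2q\re(\bm\sigma_{\bm})\Big)\\
&-C\chi'(|\alpha|+|b|)\Big(\frac{|\alpha|}{\eps}+|b|+|D|\Big).
\end{align*}
By \eqref{alpha} the last term is at least $-CL\sigma\chi'(|D|^2+|b|^2)$. The coefficient of $\chi'|b|^2$ in the first line is at least $(L^2|\mu-v_0|^2-2L)\sigma$. Fix $L$ so large that this exceeds $(CL+1)\sigma$ on $Q$, and put $L'=CL\max\sigma+1$. The right side is then at least $\chi'(|D|^2+|b|^2)$, and \eqref{alpha} finishes the proof.
\end{proof}

\begin{lemma}\label{stein}
There is a smooth $\psi$ on $Z$ with $\Le\psi\asymp|W|^2$ and $\psi=-c_0\log q+O(1)$, where $c_0\ge2$. If $U\Subset M^\circ$ is open with smooth boundary, then $U\times\D$ is Stein.
\end{lemma}
\begin{proof}
By Lemma~\ref{coord}, $-\log\eta_1-\log\eta_2$ has Levi form $\asymp|W|^2$ for small $q$. Compose it with a smooth convex function which vanishes below a large threshold and eventually has slope $1$. Extending by zero gives a psh function $\psi_1$ on $Z$, with $\Le\psi_1\asymp|W|^2$ on some set $\{q<q_1\}$.

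Apply Lemma~\ref{barrier} with $r=\re z$, $Q=\{q\ge q_1\}$ and $\chi(s)=e^{L's}$; here $Er=(1+\mu^2)/2\ne0$. This gives $\psi_2\in C^\infty(\bar Z)$ which is strictly psh on $Q$. By \eqref{levi}, $\Le\psi_2=O(|W|^2)$ everywhere. Take $\psi=C\psi_1+\psi_2$ with $C$ large.

Let $\rho(z)$ be a defining function for $U$, positive inside. We have $|E\rho|\ge q|\rho_z|$, and $\Le\rho=O(|\alpha||W|)$ by \eqref{levi}. Completing the square near $\partial U$ gives
\[\Le(-\log\rho)\ge\frac{|\alpha|^2|E\rho|^2}{\rho^2}-\frac{C|\alpha||W|}{\rho}\ge-C'q^{-2}|W|^2 .\]
The final bound also holds away from $\partial U$. Since $\Le e^\psi\ge cq^{-2}|W|^2$, the function $-\log\rho+C''e^\psi$ is a strictly psh exhaustion for large $C''$.
\end{proof}

We use two standard results.
\begin{itemize}
\item \emph{H\"ormander's estimate} \cite[VIII.6.1]{De}. Let $\omega$ be a K\"ahler form on a Stein surface, and let $\mathcal E$ be a Hermitian holomorphic vector bundle with curvature at least $\omega\otimes\Id$ in the sense of Nakano. Then every $\bar\partial$-closed $\mathcal E$-valued $(2,1)$-form in $L^2$ has a $\bar\partial$-primitive of no greater $L^2$ norm.
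\item \emph{Richberg's theorem} \cite[I.5.21]{De}. A continuous function with $i\partial\bar\partial\geq\omega$ can be uniformly approximated by smooth functions with $i\partial\bar\partial\ge\omega/2$.
\end{itemize}

\begin{proposition}\label{solve}
Let $\B$ be a matrix polynomial in $\mu$ with coefficients smooth on $M$. There are $k\ge0$ and $C$ with the following property. Let $U\Subset M^\circ$ be open with smooth boundary, let $\phi$ be bounded, continuous and psh on $U\times\D$, and let $G\in C^\infty(\bar Z,\C^n)$ be holomorphic in $\mu$. Then there is a smooth $h$ on $U\times\D$, holomorphic in $\mu$, such that
\[(\Xi+\B)h=G,\qquad\int_{U\times\D}|h|^2q^ke^{-\phi}\le C\int_{U\times\D}|G|^2q^ke^{-\phi}.\]
The integrals are with respect to Lebesgue measure.
\end{proposition}
\begin{proof}
Let $\omega=i\partial\bar\partial\psi$. This metric is comparable to the one making the frame of Lemma~\ref{frame} orthonormal. Its volume form is therefore comparable to $q^{-3}$ times Lebesgue measure.

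Let $e^1,e^2$ be the $(0,1)$-forms dual to $E,q\partial_{\bm}$. Since $\Xi+\B$ commutes with $\partial_{\bm}$, the operator $\bar\partial+\B e^1$ makes $Z\times\C^n$ a holomorphic bundle $\mathcal E$. The form $Ge^1$ is closed for this operator. The equation $(\bar\partial+\B e^1)h=Ge^1$ says exactly that $\partial_{\bm}h=0$ and $(\Xi+\B)h=G$.

Give $\mathcal E$ the constant metric, and give the canonical bundle $\mathcal K$ the metric in which $\bar e^1\wedge\bar e^2$ has length $1$. By Lemma~\ref{frame}, the Chern connection and curvature of $\mathcal E\otimes\mathcal K^{-1}$ have coefficients in $C^\infty(\bar Z)$ with respect to our coframe. So the curvature is bounded with respect to $\omega$.

Fix a large $N$, independent of $\phi$. Choose a smooth $\tilde\phi$ with $|\tilde\phi-N\psi-\phi|\le1$ and $i\partial\bar\partial\tilde\phi\ge N\omega/2$. Multiplying the bundle metric by $e^{-\tilde\phi}$ makes its curvature at least $\omega\otimes\Id$. Regard $Ge^1$ as a $(2,1)$-form with values in $\mathcal E\otimes\mathcal K^{-1}$, and apply H\"ormander's estimate on $U\times\D$. This gives the inequality with $k=c_0N-3$. The solution is smooth by elliptic regularity.
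\end{proof}

\section{Regularity of Solutions}
The following is the usual fold argument; compare \cite{PSU1,Ain,JKR}. We include it because a local version is needed.

\begin{lemma}\label{reg}
Let $f\in C^\infty(SM,\C^n)$. If $M$ is nontrapping with strictly convex boundary and $I_\A f=0$, then $u^f$ is smooth. Suppose instead that $\partial M$ is strictly convex at $x_0$ and that $I_\A f$ vanishes on the orbits described in Theorem~\ref{local}. Then over some neighbourhood of $x_0$ in $M$ there is a smooth $u$ with $(F+\A)u=-f$ which vanishes over $\partial M$.
\end{lemma}
\begin{proof}
Extend the data beyond $M$. The solution with zero data at a transversal crossing of $\partial M$ is smooth. So consider a point of $SM$ tangent to $\partial M$.

By the Morse lemma with parameters, there are coordinates $(s,a,b)$ near this point in which $a,b$ are constant on orbits and $SM=\{s^2\le a\}$. Choose smooth local solutions of $(F+\A)u_1=-f$ and $(F+\A)R=0$, with $R$ an invertible matrix. A solution vanishing at both ends of each short orbit has the form
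\[u=u_1-R\,c(a,b),\qquad c(a,b)=(R^{-1}u_1)(\pm\sqrt a,a,b),\]
where both signs give the same value. Thus $c$ is the part of $R^{-1}u_1$ even in $s$, evaluated at $s=\sqrt a$. It is smooth on $a\ge0$ by Whitney's theorem on even functions \cite{Wh}. This proves the first assertion.

For the second, replace the boundary defining function $r$ by $r-Lr^2$ with $L$ large. Then $F^2r<0$ in all directions over a small disc $M_0$ about $x_0$, with $M_0\cap M\subset O$. Each orbit of $M_0$ therefore meets $M$ in an interval. If the orbit passes close to $x_0$, at least one end of this interval lies on $\partial M\cap M_0^\circ$. Define $u$ by solving with zero data at such an end. If both ends qualify, the two definitions agree by hypothesis. By the first part of the proof, $u$ is smooth near the whole fibre over $x_0$.
\end{proof}

\section{Injectivity of $I_\A$}
We begin with a unique continuation theorem.

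\begin{theorem}\label{ucp}
Let $(M,\lambda)$ be simple and let $\A$ have degree at most $1$. Let $w:SM\to\C^n$ have only negative Fourier modes, with $V^jw\in H^1(SM)$ for all $j\geq0$. Suppose that $\mu(F+\A)w$ is holomorphic, and put $K=\pi(\supp w)$.
\begin{enumerate}
\item[(i)] If $K\subset M^\circ$, then $w=0$.
\item[(ii)] Let $z_0\in M^\circ$, and let $r\in C^\infty(M)$ satisfy $r(z_0)=0$, $dr(z_0)\ne0$ and $r>0$ on $K\setminus\{z_0\}$. Suppose that the two orbits tangent to $\{r=0\}$ at $z_0$ enter and leave $M$ outside $K$. Then $z_0\notin K$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $u$ compactly supported over $U$ and $h=\sum_{j\ge0}h_j(z)\mu^j$, define the bilinear pairing
\[(u,h)=\frac1{2\pi}\int_{SU}u\cdot h\,\mu\,d\theta\,dx\,dy=\sum_{j\ge0}\int_Uu_{-j-1}\cdot h_j\,dx\,dy .\]
It vanishes when $u$ is holomorphic. We have
\[\int_{U\times\D}|h|^2q^k\asymp\sum_j(1+j)^{-k-1}\|h_j\|^2_{L^2(U)}.\]
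So if $V^ju\in L^2$ for all $j$, then $h\mapsto(u,h)$ is bounded for the norm of $L^2(\pi(\supp u)\times\D,q^k)$.

Since $\operatorname{div}F=V\lambda$ and $F\mu^2=2i\lambda\mu^2$, integration by parts gives
\begin{equation}\label{parts}
(\mu(F+\A)u,h)=-(u,(\Xi+\B)h),\qquad\B:=\mu(2i\lambda+V\lambda-\A^T).
\end{equation}
The mode $-2$ of $2i\lambda+V\lambda$ vanishes, so $\B$ is a polynomial in $\mu$. Formula \eqref{parts} is immediate for $h$ polynomial in $\mu$. It extends by truncation to the solutions given by Proposition~\ref{solve}, provided $V^ju\in H^1$ for all $j$. Indeed, the modes of $u$ then decay rapidly in $H^1$, while those of $h$ grow at most polynomially in $L^2$.

(i) Choose a smoothly bounded $U$ with $K\subset U\Subset M^\circ$. Let $G=G_0(z)\mu^j$ with $G_0\in C_c^\infty(U,\C^n)$ and $j\ge0$. Solve $(\Xi+\B)h=G$ with $\phi=0$. Then \eqref{parts} gives $(w,G)=0$. Hence $w=0$.

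(ii) Suppose $z_0\in K$. Let $\pm v_0$ be the tangent directions and $\gamma_\pm$ their orbits. The zeros of $Er(z_0,\mu)=\mu^2r_z+r_{\bar z}$ are exactly $\mu=\pm v_0$. Choose $\vartheta\in C_c^\infty(M^\circ)$ equal to $1$ outside a thin collar of $\partial M$, so that $K_1:=K\cap\supp d\vartheta$ is disjoint from $\pi(\gamma_\pm)$. We construct a psh weight which vanishes over $K_1$ and is positive on the whole open fibre over each point near $z_0$.

By Lemma~\ref{peak} there is a continuous psh $\phi_1\ge0$ which vanishes on $K_1\times\bar\D$ and is positive on $\gamma_\pm$. Choose $c_1,\delta>0$ and a small open disc $U_1\ni z_0$, disjoint from $K_1$, such that
\begin{align*}
\phi_1\ge c_1\quad&\text{on }\bar U_1\times\{\mu:\min_\pm|\mu\pm v_0|\le2\delta\},\\
Er\ne0\quad&\text{on }Q:=\bar U_1\times\{\mu:\min_\pm|\mu\pm v_0|\ge\delta\}.
\end{align*}
Apply Lemma~\ref{barrier} to this $Q$, with
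\[\chi(s)=\int_0^se^{L'a-1/a}\,da\quad(s>0),\qquad\chi(s)=0\quad(s\le0).\]
Take $\eps$ so small that $r>\eps\max\sigma$ on $K\setminus U_1$. Then choose a smoothly bounded $U\Subset M^\circ$ containing $K\cap\supp\vartheta$, such that $r>\eps\max\sigma$ on $U\setminus U_1$. Put
\[\phi_2=c_2\,\varrho\,\chi(\sigma-r/\eps),\qquad\phi=\max(\phi_1,\phi_2),\]
with $c_2>0$ so small that $\phi_2<c_1$ everywhere.

The function $\phi$ is psh on $U\times\D$. Indeed, near a point over $U\setminus U_1$ we have $\phi_2=0$. Over $U_1$ we have $\phi=\phi_1$ where $\min|\mu\pm v_0|<2\delta$. All remaining points are interior to $Q$, where both functions are psh. Moreover $\phi=0$ over $K_1$. Since $\sigma\ge1$, we have $\phi>0$ on $U_0\times\D$ for a neighbourhood $U_0\subset U$ of $z_0$ on which $r<\eps$ and $\vartheta=1$.

Let $G=G_0(z)\mu^j$ with $G_0\in C_c^\infty(U_0,\C^n)$. Let $h^\tau$ be the solution given by Proposition~\ref{solve} for the weight $\tau\phi$, $\tau>0$. Apply \eqref{parts} to $u=\vartheta w$. The term $\vartheta\mu(F+\A)w$ is holomorphic and drops out, leaving
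\[(w,G)=-(\mu(F\vartheta)w,h^\tau).\]
The function $(F\vartheta)w$ is supported over $K_1$, where $\phi=0$. Therefore
\[|(w,G)|^2\le C\int_{K_1\times\D}|h^\tau|^2q^k\le C'\int_{U_0\times\D}|G|^2q^ke^{-\tau\phi},\]
with $C'$ independent of $\tau$. The right side tends to $0$ as $\tau\to\infty$, by dominated convergence. Thus $w=0$ over $U_0$, a contradiction.
\end{proof}

\begin{proposition}\label{holo}
Let $\A$ have degree at most $1$, and let $f$ be smooth with $f_k=0$ for $k<-1$. Let $u$ be a smooth solution of $(F+\A)u=-f$ which vanishes over $\partial M$. Under the geometric hypotheses of Theorem~\ref{main}, $u$ is holomorphic. If $u$ is only given over a neighbourhood of a strictly convex boundary point $x_0$, then $u$ is holomorphic near $x_0$.
\end{proposition}
\begin{proof}
Let $w=\sum_{k<0}u_k\mu^k$, extended by zero outside $M$. Each $V^jw$ is Lipschitz, and
\[\mu(F+\A)w=-\mu f-\mu(F+\A)(u-w)\]
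on $SM$. So $\mu(F+\A)w$ is holomorphic, also across $\partial M$. In case (a), apply Theorem~\ref{ucp}(i) on a slightly larger simple surface.

We claim that in any case $K=\pi(\supp w)$ has no convex point. Let $z_0$ be one, exhibited by a function $r$ with $r>0$ on $K\setminus\{z_0\}$ near $z_0$. The two tangent orbits satisfy $r<0$ for small nonzero times. So Theorem~\ref{ucp}(ii) applies on a small disc about $z_0$ and gives $z_0\notin K$, a contradiction.

In case (b), Lemma~\ref{convex} now shows that $K$ is empty. In the local case $x_0\notin K$, since otherwise it would be a convex point of $K$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{local}]
Let $u$ be the smooth solution from Lemma~\ref{reg}. By Proposition~\ref{holo}, $u$ is holomorphic. As $F$ is real, the same proposition applies to $\bar u,\bar\A,\bar f$, so $\bar u$ is holomorphic too. Hence $u=-p$ for a function $p$ on the base which vanishes on $\partial M$. The transport equation becomes $f=\Phi p+d_Ap$, and we compare even and odd parts.
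\end{proof}

\section{Recovering the Connection and Higgs Field}
\begin{proof}[Proof of Theorem~\ref{gauge}]
We use the standard reduction to the linear problem, as in \cite{PSU1,Ain}. Let $\A'=B+\Psi$. Let $U_\A$ and $U_{\A'}$ be the matrix solutions defining the scattering data, and put $U=U_\A U_{\A'}^{-1}$. Then $R=U-\Id$ vanishes on $\partial(SM)$ and satisfies
\[FR+\A R-R\A'=\A'-\A .\]
The map $R\mapsto\A R-R\A'$ is an attenuation of degree at most $1$ on $\C^{n\times n}$. By the proof of Theorem~\ref{main}, $R$ is a smooth function on $M$, and hence so is $U$. The odd and even parts of $FU+\A U-U\A'=0$ are the required identities.
\end{proof}

\section{Attenuated Tensor Tomography}
\begin{proof}[Proof of Theorem~\ref{tensor}]
We shift the Fourier modes as in \cite{PSU2}. Let $u$ be the smooth solution from Lemma~\ref{reg}. Then
\[\big(F+\A-i(m-1)\lambda\big)(\mu^{m-1}u)=-\mu^{m-1}f .\]
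Because $\deg\lambda\le1$, the new attenuation has degree at most $1$. The right side has no modes below $-1$. By Proposition~\ref{holo}, $u_k=0$ for $k\le-m$. Conjugating, $u_k=0$ for $k\ge m$. Take $p=-u$.
\end{proof}

\section{Failure of Injectivity for General Curves}\label{seccounter}
\begin{proof}[Proof of Theorem~\ref{counter}]
We construct a function whose transform along straight lines is extremely small, and then bend each line to make the transform vanish.

\smallskip\noindent\emph{The function.} Fix a nonzero real $\beta\in C_c^\infty((1,2))$ and put $d=1-|z|^2$. We shall choose first a large integer $m$ and then a large integer $N$. Set $\eps_2=N_2=1$, and for $k\ge3$ set $\eps_k=N^{-m}2^{-k^2}$ and $N_k=8^kN$. Define
\[f=\sum_{k\ge2}f^k,\qquad f^k=\eps_k\,\beta(2^kd)\,(z/|z|)^{N_k}.\]
The terms have disjoint supports, and $f$ is smooth and supported in $\{|z|\le1\}$.

Parametrise lines by $z=(t+ip)e^{i\theta}$. Along a line, the phase of $e^{iNt}f^k$ has $t$-derivative $N-N_kp/|z|^2$. For $k=2$ this has modulus at least $N/2$. For $k\ge3$ and $|p|\ge1/3$ it has modulus at least $N_k/8$. A derivative of the amplitude costs only a factor $2^k$. In both cases, repeated integration by parts gives
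\begin{equation}\label{nonstat}
\int e^{iNt}f^k\,dt=\eps_k\,O\big((2^kN)^{-\infty}\big),
\end{equation}
together with all derivatives in $(p,\theta)$.

\smallskip\noindent\emph{The perturbation.} Let $P_2=\{|p|\le1/3\}$, and for $j\ge3$ let
\[P_j=\{|p|\ge1/3,\ 2^{2-j}\le1-p^2\le2^{4-j}\}.\]
Choose a partition of unity $(\chi_j)_{j\ge2}$ on $(-1,1)$ with $\chi_j^{(\nu)}=O(2^{j\nu})$, such that $\supp\chi_2\subset\{|p|\le1/2\}$ and $\supp\chi_j\subset P_j$ for $j\ge3$. Put $G_j=e^{iNt}\partial_pf^j$, and let $\|G_j\|$ be its norm in $L^2(dt)$.

For $p\in\supp\chi_j$, the line crosses the whole annulus supporting $f^j$, with $t^2\ge2^{-j}$ there. Since $\partial_p\arg z=t/|z|^2$, we have $|G_j|\ge\eps_j|\beta(2^jd)\,t|$. Hence
\[\|G_j\|^2\ge c\,\eps_j^24^{-j}.\]
The argument for \eqref{nonstat} also gives $\int G_j^2\,dt=\|G_j\|^2O((2^jN)^{-\infty})$. Define
\[B(t,p,\theta)=\sum_j\frac{2\chi_j(p)\,\bar G_j}{\|G_j\|^2}.\]
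For $c\in\C$, consider the curve $\Gamma(t)=(t+i(p+y))e^{i\theta}$ with $y=\re(cB)$. Let $s(t)$ be its arclength, normalised so that $s=t$ for $t\le-1$, and put
\[T(c,p,\theta)=\int f(\Gamma)\,e^{iNs}\,|\Gamma'|\,dt .\]
Arclength is unchanged to first order in $c$, and the $G_j$ have disjoint supports. So the real derivative of $T$ at $c=0$ is
\begin{equation}\label{lin}
c\ \longmapsto\ \int y\sum_jG_j\,dt=c+\bar c\sum_j\chi_j\frac{\int G_j^2\,dt}{\|G_j\|^2}.
\end{equation}
For large $N$ this is uniformly close to the identity.

\smallskip\noindent\emph{Solving $T=0$.} Work on $P_j$ and put $\Lambda=2^jN$. Only the $\chi_i$ with $|i-j|\le2$ occur there. If $|y|\le2^{-j}$, the curve meets only the terms $f^k$ with $k\ge j-4$. Consequently there is $C_0$ such that, for $|c|\le\eps_j\Lambda^{-C_0}$, every derivative of $\eps_jB$ in $(t,p,\theta)$ and of $T/\eps_j$ in $(c/\eps_j,p,\theta)$ is bounded by a constant times a power of $\Lambda$.

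The constants and powers depend on the order of the derivative and on $m$, but not on $j$ or $N$. On $P_2$ they are also independent of $m$, since there $B$ involves only $f^2$, and $\|f\|_{C^\nu}\le C_\nu N^\nu$. By \eqref{nonstat},
\begin{align*}
\|T(0,\cdot)\|_{C^\nu}&=\eps_j\,O(\Lambda^{-\infty})&&\text{on }P_j,\ j\ge3,\\
\|T(0,\cdot)\|_{C^\nu}&=O(N^{\nu-m})&&\text{on }P_2 .
\end{align*}
The second line uses the trivial bound for the terms with $k\ge3$.

Increase $C_0$ if necessary. By \eqref{lin} and the bound on second derivatives, $c\mapsto c-T(c,p,\theta)$ has Lipschitz constant at most $1/2$ on $|c|\le\eps_j\Lambda^{-C_0}$. For $m$ and then $N$ large, this disc contains $\{|c|\le2|T(0,p,\theta)|\}$. So $T=0$ has a unique solution $c(p,\theta)$ in the latter disc. It is smooth on $|p|<1$ by the implicit function theorem.

Differentiate the equation $T(c(p,\theta),p,\theta)=0$ repeatedly. Each resulting term contains a factor $c$, a derivative of $c$, or a derivative of $T(0,\cdot)$. By induction, the derivatives of $c$ up to order $l+2$ are bounded by a power of $\Lambda$ times $\|T(0,\cdot)\|_{C^{l+2}}$ on $P_2$, and the same holds to every order on $P_j$ for $j\ge3$. Thus $y=\re(c(p,\theta)B)$ is $O(\Lambda^{-\infty})$ with all derivatives on $P_j$ for $j\ge3$. On $P_2$,
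\[\|y\|_{C^{l+2}}=O(N^{C_l-m}),\]
with $C_l$ independent of $m$. In particular $y$ extends smoothly by zero to $|p|\ge1$, where $T=0$ trivially. Taking $m>C_l$ and then $N$ large makes $\|y\|_{C^{l+2}}$ as small as we please.

\smallskip\noindent\emph{The flow.} The map $(t,p,\theta)\mapsto(\Gamma,\Gamma'/|\Gamma'|)$ is a compactly supported, $C^{l+1}$-small perturbation of a diffeomorphism onto $S\C$. Hence it is a diffeomorphism. The curvature of the curves $\Gamma$ therefore defines a smooth, $C^l$-small function $\lambda$ whose orbits are these curves. By openness, $(M,\lambda)$ is simple. On each orbit $I_{iN}f$ is a nonzero multiple of $T$, so it vanishes. This contradicts the conclusion of Theorem~\ref{main}, which would give $dp=0$, hence $p=0$ and $f=0$.

Finally, take zero connections and the Higgs fields
\[\Phi=\begin{pmatrix}iN&0\\0&0\end{pmatrix},\qquad\Psi=\begin{pmatrix}iN&f\\0&0\end{pmatrix}.\]
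Their scattering data differ only in the upper right entry, by $I_{iN}f=0$. A gauge relating the two pairs would satisfy $dU=0$ and $U|_{\partial M}=\Id$. This is impossible, because $\Phi\ne\Psi$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ain} G. Ainsworth, \emph{The attenuated magnetic ray transform on surfaces}, Inverse Probl. Imaging 7 (2013); arXiv:1205.2392.
\bibitem{AD} Y. M. Assylbekov, N. S. Dairbekov, \emph{The X-ray transform on a general family of curves on Finsler surfaces}, J. Geom. Anal. 28 (2018).
\bibitem{AR} Y. M. Assylbekov, F. T. Rea, \emph{The attenuated ray transforms on Gaussian thermostats with negative curvature}, arXiv:2102.04571.
\bibitem{BGL} S. Betel\'u, R. Gulliver, W. Littman, \emph{Boundary control of PDEs via curvature flows: the view from the boundary, II}, Appl. Math. Optim. 46 (2002).
\bibitem{BMP} J. Bohr, F. Monard, G. P. Paternain, \emph{Local and global blow downs of transport twistor space}, arXiv:2403.05985.
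\bibitem{BP1} J. Bohr, G. P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{BP2} J. Bohr, G. P. Paternain, \emph{Zoll magnetic structures and ruled surfaces}, arXiv:2606.25173.
\bibitem{Bo1} J. Boman, \emph{An example of non-uniqueness for a generalized Radon transform}, J. Anal. Math. 61 (1993), 395--401.
\bibitem{Bo2} J. Boman, \emph{Local non-injectivity for weighted Radon transforms}, Contemp. Math. 559 (2011).
\bibitem{De} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, 2012.
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{JKR} S. R. Jathar, M. Kar, J. Railo, \emph{Loop group factorization method for the magnetic and thermostatic nonabelian ray transforms}, arXiv:2312.06023.
\bibitem{PS} G. P. Paternain, M. Salo, \emph{The non-Abelian X-ray transform on surfaces}, J. Differential Geom. 123 (2023).
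\bibitem{PSU1} G. P. Paternain, M. Salo, G. Uhlmann, \emph{The attenuated ray transform for connections and Higgs fields}, Geom. Funct. Anal. 22 (2012).
\bibitem{PSU2} G. P. Paternain, M. Salo, G. Uhlmann, \emph{Tensor tomography on surfaces}, Invent. Math. 193 (2013).
\bibitem{SU} M. Salo, G. Uhlmann, \emph{The attenuated ray transform on simple surfaces}, J. Differential Geom. 88 (2011).
\bibitem{Wh} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. 10 (1943).
\bibitem{TT} \emph{Tensor tomography from two local theorems}, arXiv:2612.35865.
\bibitem{LR} \emph{Local and global lens rigidity and tensor tomography on Riemannian surfaces}, arXiv:2612.40316.
\end{thebibliography}
\end{document}
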